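# Uniform rigidity of ancient ovals and the simplex conjecture of Angenent, Daskalopoulos and Šešum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a rigidity theorem for ancient ovals of mean curvature flow that stays uniform when the ovals degenerate and the asymptotic cylinder changes dimension. An oval is determined by its second fundamental form at one sufficiently cylindrical waist point. The ovals are nondegenerate and form a smooth family. Explicit coordinates extend to the compactified moduli space and linearize the rescaled flow. This proves the simplex conjecture of Angenent, Daskalopoulos and Šešum in all dimensions.

## 1. Introduction

Throughout, $n\ge2$, $N=n+1$ and $m=n-1$. An *ancient oval* is a compact ancient noncollapsed mean curvature flow in $\mathbb R^N$ other than a shrinking sphere. It shrinks to a point, its *centre*. Its tangent flow at $-\infty$ is a cylinder $\mathbb R^k\times S^{n-k}$, and the copy of $\mathbb R^k$ through the centre is its *axis*.

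### Previous results

Ovals were constructed by White, Haslhofer–Hershkovits and Du–Haslhofer (see [DH]). Following [ADS1] and [CDDHS], Choi, Du and Zhu [CDZ] proved spectral uniqueness. Two ovals that are $\kappa$-quadratic at a very negative time coincide if their unstable and neutral modes agree at that time. They also proved reflection symmetry and a local Lipschitz stability estimate.

Bamler and Lai [BL1, BL2] then classified all ancient asymptotically cylindrical flows. For each fixed $k$ they parametrized the ovals homeomorphically by a matrix $\mathsf Q$ defined at time $-\infty$. See [CDZh, CH] for other proofs of parts of this classification. A linearized theory was developed for translators in $\mathbb R^4$ in [CHH].

These theorems do not determine how the families for different $k$ fit together. Angenent, Daskalopoulos and Šešum [ADS2] formulated that problem as follows. Let $\mathcal H$ be Huisken's Gaussian area, and fix $0<c_0<\mathcal H(S^n)$ and $\mathcal H(\mathbb R^{n-1}\times S^1)<c_1<2$. Let $\mathcal I$ be the space of closed convex sets $K=-K$ with nonempty interior that lie on a complete orbit $(K_\tau)_{\tau\in\mathbb R}$ of rescaled mean curvature flow with $c_0\le\mathcal H\le c_1$. It carries the local Hausdorff topology.

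**Conjecture** [ADS2]. *The flow on $\mathcal I/SO(N)$ is topologically conjugate to the flow $[b_0:\dots:b_m]\mapsto[b_0:e^\tau b_1:\dots:e^{m\tau}b_m]$ on the closed simplex $\Delta_m$.*

They proved that $\mathcal I$ is compact, path connected and Čech acyclic. They also proved the conjecture for $n=2$ and gave a conditional argument for $n=3$. To my knowledge the general case has remained open.

### New results

A *waist point* of an oval is a point of a time slice whose orthogonal projection to the axis is the centre. At such a point, $k$ principal directions are parallel to the axis. We call their curvatures *axial*. The following theorems hold for every sufficiently small $\varepsilon>0$, where the smallness depends only on $n$.

**Theorem A (one-point rigidity).** *Let $1\le k\le m$, $r>0$ and $a_1,\dots,a_k\in(0,\varepsilon)$. Up to rigid motion and time translation, exactly one ancient oval with $k$-dimensional axis has a waist point at distance $r$ from its centre with axial curvatures $a_1H,\dots,a_kH$.*

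In contrast with [CDZ], the data are taken at one point, and the ratios $a_i/a_j$ are arbitrary.

For $K\in\mathcal I$ define $U:\mathbb R^N\to[0,\infty)$ by $\{U\le u\}=\sqrt u\,K_{-\log u}$. The unrescaled flow is then $M_t=\{U=-t\}$. Let $X\subset\mathcal I$ consist of the sets that are invariant under all coordinate reflections and whose cylinder at $-\infty$ has axis in $\mathbb R^m\times\{0\}$. Every element of $\mathcal I$ can be rotated into $X$.

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. With subscripts on $U$ denoting partial derivatives, define
$$r_i(K)=\int_0^\infty\chi\big(U_{ii}(re_N)/\varepsilon\big)\,dr\in[0,\infty],\qquad 1\le i\le m .$$
Roughly, $r_i$ is the waist radius at which the $i$-th direction stops being almost flat.

**Theorem B (global rigidity).**

1. *The map $\mathbf r=(r_1,\dots,r_m):X\to[0,\infty]^m$ is a homeomorphism, and $\mathbf r(K_\tau)=e^{\tau/2}\mathbf r(K)$.*
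2. *The space $\mathcal I$ is $O(N)$-equivariantly homeomorphic to*
$$\mathcal Z=\{Z\in\mathrm{Sym}(N):0\le Z\le 1,\ \dim\ker(1-Z)\ge2\},$$
*and the flow becomes $\dot Z=Z-Z^2$. In particular, $\mathcal I$ is contractible.*
3. *The conjecture above holds for every $n\ge2$.*

For $\mathbf r\in(0,\infty)^k$, let $U^{\mathbf r}$ belong to the oval with coordinates $(\mathbf r,\infty,\dots,\infty)$. A function is *even* if it is even in every coordinate.

**Theorem C (smoothness and nondegeneracy).** *The function $u^{\mathbf r}(x)=U^{\mathbf r}(x)-U^{\mathbf r}(e_N)$ is $C^\infty$ in $(\mathbf r,x)\in(0,\infty)^k\times(\mathbb R^N\setminus\{0\})$. For $2<\gamma<2+2/n$, the even solutions of the linearized level set equation on $\mathbb R^N\setminus\{0\}$ that are $O(|x|^\gamma)$ at infinity have the basis $1,\partial_{r_1}u^{\mathbf r},\dots,\partial_{r_k}u^{\mathbf r}$.*

The Bamler–Lai classification is an input to the proofs. There are two main new ingredients. A barrier built from $|x|-C/H$ gives linear estimates uniformly on $X$, with no analysis of tip or collar regions. An exact identity for the reciprocal axial curvatures controls Jacobi fields through the transitions between cylinders. The compactness arguments follow the scaling method of Simon [S]. The linear growth of the reciprocal curvatures is a form of the familiar Riccati equation for the neutral modes, used for example in [CDZ, BL1].

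## 2. Preliminaries

Constants $c,C$ depend only on $n$ and on fixed exponents, unless stated otherwise. We use the following known results.

**(P1)** [ADS2] The space $\mathcal I$ is compact, and the flow and $\mathcal H$ are continuous on it. The fixed points are the sphere and the cylinders, whose energies increase strictly with the dimension of the axis. Every other orbit connects two fixed points, and $\mathcal H$ decreases strictly along it.

Each $K\in\mathcal I$ is the product of a linear space and a compact convex body. The boundary of this body has positive definite second fundamental form and shrinks to a round point at $t=0$ (Huisken, Gage–Hamilton). By backward uniqueness [Hu], the semiflow on $\mathcal I$ is a flow.

**(P2)** [BL2, Theorems 1.2–1.4; BL1, Section 7] The flows in $\mathcal I$ are noncollapsed and rotationally symmetric about the axis of their cylinder at $-\infty$. Those with a given axis $\mathbb R^k$ are mapped homeomorphically by $\mathsf Q$ onto the nonnegative symmetric $k\times k$ matrices. This map is $O(k)$-equivariant [BL1, Proposition 7.8]. Each flow is the product of $\ker\mathsf Q$ and a compact flow. Every ancient oval is a space-time translate of one of these flows.

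**(P3)** Ancient noncollapsed flows are noncollapsed with constant $1$ [Br, HK1]. Hence $|\nabla^lA|\le C_lH^{l+1}$ [HK2]. Comparison with an inscribed ball gives $H\ge c/\sqrt U$. Hamilton's Harnack inequality [Ha] says that the support function is concave in $t$, so $U$ is convex and $U\le x\cdot DU$.

Thus on $\{U>0\}$, with outer normal $\nu=DU/|DU|$, we have
$$\Delta U-D^2U(\nu,\nu)=1,\qquad |DU|=1/H,$$
$$c\le H\sqrt U\le |x|/\sqrt U,\qquad |D^lU|\le C_lH^{l-2}\quad(l\ge1).\tag{2.1}$$
In particular, convergence in $\mathcal I$ implies locally smooth convergence of $U$ wherever the limit is positive. *Rescaling by $R$* means replacing $U$ by $R^{-2}U(R\,\cdot)$, that is, replacing $K$ by $K_{-2\log R}$.

Let $\Sigma_S$ be the cylinder with axis $\mathbb R^S=\operatorname{span}\{e_i:i\in S\}$, so that $\Sigma_\emptyset$ is the sphere. If $K\in\mathcal I$ is invariant under the coordinate reflections, define $S^\pm(K)$ by $K_\tau\to\Sigma_{S^\pm}$ as $\tau\to\pm\infty$. Then $K$ is $\mathbb R^{S^+}$ times a compact set. Moreover $S^+\subset S^-$, with equality only at fixed points.

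**Lemma 1.** *Let $K^j\to K$ be such sets, with $S^-(K^j)=S$.*

*(a) We have $S^-(K)\subset S$.*

*(b) If $S^-(K)=S$ and $R_j\to\infty$, then the rescalings of $K^j$ by $R_j$ converge to $\Sigma_S$.*

*Proof.* (a) The closure $\mathcal C$ of $\{S^-=S\}$ is compact and invariant, so it contains $\Sigma_{S^-(K)}$. Suppose $\Sigma_T\in\mathcal C$ with $T\ne S$. Take a closed neighbourhood of $\Sigma_T$ containing no other fixed point. Follow points of $\{S^-=S\}$ tending to $\Sigma_T$ backwards until they first reach its boundary. The elapsed times tend to infinity, so a limit $K'\in\mathcal C$ of these boundary points has its forward orbit in the neighbourhood. Hence $T=S^+(K')\subsetneq S^-(K')$ and $\Sigma_{S^-(K')}\in\mathcal C$. This step can be repeated until $S$ is reached, so $T\subset S$.

(b) Any limit $K'$ has $\mathcal H(K')\ge\sup_\tau\mathcal H(K_\tau)=\mathcal H(\Sigma_S)$, and $S^-(K')\subset S$ by (a). By (P1), $K'=\Sigma_S$. ∎

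It follows that $X$ is compact and that $U(re_N)\asymp r^2$ uniformly on $X$. For $\emptyset\neq S\subset\{1,\dots,m\}$ put
$$X_S=\{K\in X:S^-=S,\ S^+=\emptyset\}.$$
By (P2), $X_S$ corresponds to the positive diagonal matrices. It is therefore a connected topological manifold of dimension $|S|$.

For $K\in X$ and $i\le m$ put
$$a_i(s)=U_{ii}(e^se_N)\in[0,1].$$
This is the $i$-th principal curvature divided by $H$. It vanishes identically if $i\in S^+$ and is positive otherwise. As $s\to\pm\infty$, it tends to $0$ if $i\in S^\mp$, and to a number at least $1/n$ otherwise.

## 3. Uniform linear estimates

Let $K\in X$. The linearized level set operator is
$$Pg=\Delta g-D^2g(\nu,\nu)-2(\partial_\nu\nu)\cdot Dg=\Delta_{M_t}g+2\nabla\log H\cdot\nabla g-\partial_tg .$$
Here $\nabla$ is the tangential gradient and $\partial_t=-H\partial_\nu$. We have
$$PU=1,\qquad PU_i=0,\qquad P(J/H)=H^{-1}(\Delta_{M_t}+|A|^2-\partial_t)J .$$

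### The barrier

By the last identity and (P3),
$$P(1/H)=|A|^2/H\ge H/n,\qquad P|x|\le n/|x|+2|\nabla\log H|\le CH .$$
So $P(|x|-C_1/H)\le0$ for a suitable $C_1$. Choose $C_2$ such that
$$\zeta:=|x|-C_1/H+C_2\sqrt U\ \ge\ |x|+\sqrt U .$$
Then $P\zeta\le C/\sqrt U$ and $|\nabla\zeta|\le C$. Put
$$\rho=\zeta/\sqrt U\asymp|x|/\sqrt U,\qquad W=W_{\gamma,p}=U^{\gamma/2}\rho^p=U^{(\gamma-p)/2}\zeta^p .$$
Note that $\rho\ge1$. Since $\nabla U=0$, the chain rule gives, for $p\ge1$,
$$PW\le\Big(\frac{\gamma-p}2+\frac{C_p}\rho\Big)\frac WU.\tag{3.1}$$

**Lemma 2.** *Let $u_0>0$.*

*(a) For $\gamma\ge0$ and $p\ge\gamma+1$ there is $L=L(n,p)$ with the following property. If $B\ge0$, $Pg\ge-BW/U$, and $g/W$ is bounded above on $\{U\ge u_0\}$, then on this set*
$$\sup g/W\le\max\Big(4B,\ \sup_{\rho\le L}g/W\Big).$$

*(b) A solution of $Pg=0$ on $\{U\ge u_0\}$ that has polynomial growth and vanishes on some $\{U\ge u_1\}$ vanishes identically.*

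*Proof.* (a) Choose $L$ so that both $W$ and $W^*=\zeta W$ satisfy $Pw\le-w/(4U)$ on $\{\rho\ge L\}$. Let $B_1$ be the claimed bound, and let $\delta>0$. The function $G=g-B_1W-\delta W^*$ is negative on $\{\rho\le L\}$ and outside a compact set. It satisfies $PG>0$ on $\{\rho>L\}$. At a maximum we would have $PG\le0$, also on the final time slice $\{U=u_0\}$. Hence $G\le0$. Let $\delta\to0$.

(b) For $p$ large and $\gamma$ very negative, (3.1) gives $PW<0$ everywhere. Compare $\pm g$ with $\delta W$ on $\{u_0\le U\le u_1\}$ and let $\delta\to0$. ∎

Let $\Omega=\{U\ge U(e_N)\}$ and $\|g\|_{\gamma,p}=\sup_\Omega|g|/W_{\gamma,p}$. We write $g=O_\gamma(B)$ if for every $l\ge0$
$$|D^lg|\le C_l\,B\,U^{(\gamma-l)/2}\rho^{p_l}\quad\text{on }\Omega .$$
In an implication, the constants $C_l,p_l$ of the conclusion depend only on $n$, the exponents, and the constants of the hypotheses. They never depend on $K$. Orders add under multiplication and drop by one under differentiation. By (2.1), $U=O_2(1)$, $H=O_{-1}(1)$ and $\nu=O_0(1)$.

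On a backward parabolic ball of radius $c/H$, the functions $U,\rho,H$ vary by bounded factors. After scaling this ball to unit size, $P$ is uniformly parabolic with uniformly smooth coefficients. Interior Schauder estimates and (2.1) therefore give
$$\|g\|_{\gamma,p}\le B,\quad Pg=O_{\gamma-2}(B)\quad\Longrightarrow\quad g=O_\gamma(B).\tag{3.2}$$

**Lemma 3 (compactness).** *Let $K^j\in X$, $\|g^j\|_{\gamma,p}=1$ and $Pg^j=O_{\gamma-2}(B_j)$. Assume $B_j\to0$, $\gamma\ge0$ and $p\ge\max(\gamma+1,p_0)$. Along a subsequence there are $R_j$ such that the rescalings of $K^j$ by $R_j$ converge in $X$ and $R_j^{-\gamma}g^j(R_j\,\cdot)$ converges smoothly to a function $g$. On the limit flow, $g\not\equiv0$, $Pg=0$ and $|g|\le W$. Moreover, either*

* **(I)** *$R_j=1$, and $g$ is defined on $\Omega$; or*
* **(II)** *$R_j\to\infty$, and $g$ is defined on $\{U>0\}$.*

*Proof.* Lemma 2(a), applied to $\pm g^j$, gives points $x^j$ with $\rho\le L$ and $|g^j|\ge W/2$. If $U^j(x^j)$ stays bounded, take $R_j=1$. Otherwise take $R_j=U^j(x^j)^{1/2}\to\infty$. Convergence follows from (3.2) and the compactness of $X$. The limit is nonzero at $\lim x^j/R_j$. ∎

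### Liouville theorems

For $i\le m$, call a function *$i$-odd* if it is odd in $x_i$ and even in the other coordinates. In the rest of this section, even functions come with an exponent $\gamma\in(2,2+2/n)$, and $i$-odd functions with an exponent $\gamma\in(1,2)$.

**Lemma 4.** *On $\Sigma_S$, let $g$ be even or $i$-odd, with $Pg=0$ and $|g|\le CW_{\gamma,p}$ on $\Omega$. Then $g=0$ in each of these cases:*

* *the equation and the bound hold on all of $\{U>0\}$;*
* *$g$ is even, $g(e_N)=0$, and $g_{ii}(e_N)=0$ for all $i\in S$;*
* *$g$ is $i$-odd and $g_i(e_N)=0$.*

*Proof.* Write $x=(x',x'')\in\mathbb R^S\times\mathbb R^{d+1}$. Then $U=|x''|^2/(2d)$, and with $y=x'/\sqrt U$,
$$UP=\Delta_y-\tfrac12y\cdot\nabla_y+\tfrac1{2d}\Delta_{S^d}+U\partial_U .$$
Expand $g$ in products of Hermite polynomials of degree $q$ and spherical harmonics of degree $l$. Each coefficient is a multiple of $U^{\mu/2}$, where $\mu=q+l(l+d-1)/d$. It vanishes if $\mu>\gamma$, by the bound as $U\to\infty$. So an even $g$ is a combination of $1$ and the functions $x_i^2-2U$, $i\in S$. An $i$-odd $g$ is a multiple of $x_i$. All three assertions follow, the first by letting $U\to0$. ∎

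**Lemma 5.** *Let $K\in X$. Consider solutions of $Pg=0$ on $\Omega$ with $\|g\|_{\gamma,p}<\infty$.*

*(a) For all sufficiently large $T$, depending on $K,\gamma,p$, every even solution with $g_{ii}(Te_N)=0$ for all $i\in S^-(K)$ is constant.*

*(b) Every $i$-odd solution is a multiple of $U_i$ if $i\notin S^+(K)$, and of $x_i$ if $i\in S^+(K)$.*

*Proof.* We may assume $p\ge\gamma+1$. Suppose that (a) fails along $T_j\to\infty$. Subtract constants so that the counterexamples vanish at $T_je_N$. Rescale by $T_j$ and normalize their norms to $1$, which is possible by Lemma 2(b). Lemmas 3 and 1(b) give a nonzero solution on $\Sigma_{S^-(K)}$, contradicting Lemma 4.

The same argument shows that $g\mapsto g_i(Te_N)$ is injective on $i$-odd solutions for large $T$. So these form a space of dimension at most one. It contains the function named in (b). ∎

Fix $\eta=1/(2n)$. Given $a_*>0$ and an even solution $f$, put
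$$E(s)=\sup\big\{e^{-\eta(s'-s)}|f_{ii}(e^{s'}e_N)|:\ s'\ge s,\ i\le m,\ a_i(s')<a_*\big\},$$
with $\sup\emptyset=0$.

**Proposition 6.** *The following hold uniformly for $K\in X$.*

*(a) Let $g$ be $i$-odd, with $g=O_\gamma(B')$ for some finite $B'$. If $Pg=O_{\gamma-2}(B)$ and $|g_i(e_N)|\le B$, then $g=O_\gamma(B)$, with constants independent of $B'$.*

*(b) If $f$ is even, $Pf=0$ and $\|f\|_{2+\eta,4}<\infty$, then $f-f(e_N)=O_{2+\eta}(E(0))$, with constants depending also on $a_*$.*

*Proof.* By (3.2), it suffices to bound the weighted supremum norms.

(a) If the bound fails, fix $p$ large, normalize a sequence of counterexamples, and apply Lemma 3. By Lemmas 5(b) and 2(b), the limit $g$ is a nonzero multiple of $U_i$ or of $x_i$. So $g_i(re_N)$ is nonzero at $r=1$ and has a nonzero limit as $r\to0$. But $g_i(e_N)=0$ in case (I), and $g_i(re_N)=O(r^{\gamma-1})$ in case (II).

(b) If the bound fails, there are solutions with $f^j(e_N)=0$, $\|f^j\|_{2+\eta,4}=1$ and $E^j(0)\to0$. Let $g$ be the limit from Lemma 3. Suppose $r\ge1$ and the limit flow has $U_{ii}(re_N)<a_*$. Then
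$$|g_{ii}(re_N)|=\lim R_j^{-\eta}|f^j_{ii}(R_jre_N)|\le\lim r^\eta E^j(0)=0 .$$
This applies to all large $r$ and all $i$ in the set $S^-$ of the limit flow. By Lemmas 5(a) and 2(b), $g$ is constant. Then $g=0$, because $g(e_N)=0$ in case (I) and $|g|\le W$ on $\{U>0\}$ in case (II). This is a contradiction. ∎

## 4. The reciprocal curvatures

For $i\le m$ with $i\notin S^+(K)$, put $\beta_i=1/a_i$.

**Proposition 7.**

*(a) We have $|\beta_i'|\le C$. If $K\to\Sigma_S$ with $i\in S$, then $\beta_i'(0)\to2$.*

*(b) Let $K$ be compact. Let $f$ be an even solution of $Pf=0$ on $\mathbb R^N\setminus\{0\}$ with $\|f\|_{2+\eta,4}<\infty$. Then the variation $\xi_i(s)=-f_{ii}(e^se_N)/a_i(s)^2$ of $\beta_i$ satisfies $|\xi_i'|\le CE$, where $C=C(n,a_*)$.*

*Proof.* By rescaling, it suffices to work at $s=0$. Put $\Lambda g=-2\partial_\nu(Hg)$. This operator lowers orders by two. Since $\nu_i=HU_i$, the formula for $P$ gives
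$$Px_i=\Lambda U_i .$$
With $a=a_i(0)$, define $\phi=U_i/a$ and $\psi=(x_i-\phi)/a$. Then
$$P\phi=0,\quad P\psi=\Lambda\phi,\quad \phi_i(e_N)=1,\quad\psi_i(e_N)=0,\quad\psi_{iN}(e_N)=\beta_i'(0).\tag{4.1}$$
The last identity comes from differentiating $\psi_i(e^se_N)=(a-a_i(s))/a^2$. Two applications of Proposition 6(a) give
$$\phi,\ \psi=O_{1+\eta}(1),\qquad\text{where}\quad U_i=a\phi=a(x_i-a\psi).\tag{4.2}$$
Hence $|\beta_i'(0)|\le C$.

If $K\to\Sigma_S$ with $i\in S$, then $a\to0$ and so $\phi\to x_i$. Any limit of $\psi$ solves $P\psi=\Lambda x_i=x_i/U$ on the cylinder. By Lemma 4 it equals $x_i\log(U/U(e_N))$. So $\beta_i'(0)\to2$, which proves (a).

For (b), replace $U$ by $U+\lambda f$ in the definitions of $H=1/|DU|$, $\nu$, $P$, $\Lambda$, $a$, $\phi$ and $\psi$, using the first formula for $P$. Let a dot denote $\partial_\lambda$ at $\lambda=0$. On compact subsets of $\mathbb R^N\setminus\{0\}$, the function $U+\lambda f$ solves the level set equation up to an error $O(\lambda^2)$ in every $C^l$ norm. So the first two identities of (4.1) hold up to $O(\lambda^2)$, and the others hold exactly. Therefore
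$$P\dot\phi=-\dot P\phi,\qquad P\dot\psi=-\dot P\psi+\dot\Lambda\phi+\Lambda\dot\phi,$$
$$\dot\phi_i(e_N)=\dot\psi_i(e_N)=0,\qquad\dot\psi_{iN}(e_N)=\xi_i'(0).$$

Write $E=E(0)$. Proposition 6(b) gives $\dot\nu=H\nabla f=O_\eta(E)$ and $\dot H=-H^2\partial_\nu f=O_{\eta-1}(E)$. So $\dot P$ and $\dot\Lambda$ map $O_{1+\eta}(1)$ to $O_{2\eta-1}(E)$.

The functions $\dot\phi,\dot\psi$ are linear combinations of $f_i,U_i,x_i$. They therefore satisfy the finiteness hypothesis of Proposition 6(a) with $\gamma=1+2\eta<2$. That proposition gives first $\dot\phi=O_{1+2\eta}(E)$ and then $\dot\psi=O_{1+2\eta}(E)$. Hence $|\xi_i'(0)|\le CE$. ∎

**Lemma 8.** *There is $a_*=a_*(n)<1/(2n)$ such that*
$$0<a_i(s_1)\le a_*\quad\Longrightarrow\quad\beta_i(s)\ge\beta_i(s_1)+s-s_1-C\quad\text{for all }s\ge s_1.\tag{4.3}$$
*If $i\notin S^-$, then $a_i>a_*$ everywhere. If $i\in S^-\setminus S^+$, then $\sigma_i=\min\{s:a_i(s)\le a_*\}$ is finite, and*
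$$\beta_i(s)\asymp1+(s-\sigma_i)_+.\tag{4.4}$$
*On $X_S$, the numbers $\sigma_i$, $i\in S$, are locally bounded, and*
$$\rho\le C_K(1+\log_+U)\tag{4.5}$$
*with $C_K$ locally bounded.*

*Proof.* By Proposition 7(a), the finite set of fixed points of $X$ has an open neighbourhood $\mathcal N$ in which $0<a_i(0)\le1/(2n)$ implies $\beta_i'(0)\ge1$. By compactness, $\mathcal H$ drops by a definite amount in the unit time following any moment outside $\mathcal N$. So every orbit spends total time at most $C$ outside $\mathcal N$.

Together with $|\beta_i'|\le C$, this gives $\beta_i(s)-\beta_i(s_1)\ge s-s_1-C_0$ whenever $\beta_i\ge2n$ on $[s_1,s]$. Take $1/a_*=2n+C_0+1$. Then (4.3) follows by continuity. The next two assertions follow from the limits of $a_i$ at $\pm\infty$, together with $\beta_i\ge1$ and $|\beta_i'|\le C$.

The number $\sigma_i$ is locally bounded below by (4.4) at $s=0$. It is locally bounded above because $a_i(s)<a_*$ is an open condition.

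For (4.5), note that (4.1) and (4.2) give $U_i(z)\ge c\,a_i(0)$ at $z=e_N+c'e_i\in\Omega$, for a small fixed $c'>0$. Suppose $U(x)\le U(e_N)$. By symmetry and convexity, $U(|x_i|e_i)\le U(z)$, so $DU(z)\cdot(|x_i|e_i-z)\le0$. Hence $|x_i|\le C\beta_i(0)$ for $i\in S$. For $i\notin S$, rotational symmetry gives $|x_i|\le1$. Apply this at every scale and use (4.4). ∎

We fix this $a_*$ in the definition of $E$, and assume $2\varepsilon<a_*$. By Lemma 8,
$$r_i=0\iff i\in S^+,\qquad r_i=\infty\iff i\notin S^-.\tag{4.6}$$

**The map $\mathbf r$ is continuous on $X$.** Where $r_i(K)=\infty$, this follows from Fatou's lemma. Otherwise $a_i(s_1)$ is as small as we wish for some $s_1$. By (4.3), all nearby sets then have $a_i<\varepsilon$ on $[s_1,\infty)$, and dominated convergence applies.

## 5. Uniform nondegeneracy

For $K\in X_S$, let $\mathcal J(K)$ be the space of even solutions of $Pf=0$ on $\mathbb R^N\setminus\{0\}$ that are $O(|x|^{2+\delta})$ at infinity for some $\delta<\eta/2$.

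**Proposition 9.** *There is $\varepsilon_0(n)\in(0,a_*)$ with the following property. Let $K\in X_S$ and $f\in\mathcal J(K)$. Then $E(s)=O(s^{-2})$ as $s\to\infty$. If for every $i\in S$ there is $s_i$ with*
$$a_i(s_i)\le\varepsilon_0,\qquad f_{ii}(e^{s_i}e_N)=0,$$
*then $f$ is constant.*

The $s_i$ may be arbitrarily far apart, and the flow may pass near several different cylinders between them.

*Proof.* Put $\omega_i(s)=(1+|s-\sigma_i|)^{-2}$ and $\omega=\sum_{i\in S}\omega_i$, so that $\int_{\mathbb R}\omega\le2m$. If $a_i(s')<a_*$, then $i\in S$ and $a_i(s')^2\le C\omega_i(s')$. Also $\omega_i(s')\le(1+|s'-s|)^2\omega_i(s)$. Hence
$$E(s)\le C\sum_{i\in S}\omega_i(s)\sup_{s'\ge s}e^{-\eta(s'-s)/2}|\xi_i(s')|.\tag{5.1}$$

Let $\xi=(\xi_i)_{i\in S}$. By the growth assumption, (3.2) and (4.4), the quantity
$$B(s)=\sup_{s'\ge s}e^{-\eta(s'-s)/2}|\xi(s')|$$
is finite. Proposition 7(b) and (5.1) give $|\xi'|\le C\omega B$. Since $B(s')\le e^{\eta(s'-s)/2}B(s)$ for $s'\ge s$, integration gives
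$$B(s)\le|\xi(s)|+CB(s)\int_s^\infty\omega .$$
For large $s$ we obtain $B\le2|\xi|$, and so $|\xi'|\le C\omega|\xi|$. Thus $\xi$ is bounded as $s\to\infty$, and $E=O(s^{-2})$ by (5.1).

In particular $I(s)=\int_s^\infty E$ is finite. Put $s_*=\min_i s_i$. Since $\xi_i(s_i)=0$, Proposition 7(b) gives
$$\sup_{s'\ge s}|\xi_i(s')|\le CI(\min(s,s_i)).$$
By (5.1), for $s\ge s_*$,
$$E(s)\le C\omega(s)I(s)+CI(s_*)\sum_{i\in S}\omega_i(s)\mathbf 1_{\{s\ge s_i\}} .$$
By (4.4),
$$\int_{s_i}^\infty\omega_i=(1+s_i-\sigma_i)^{-1}\le Ca_i(s_i)\le C\varepsilon_0 .$$
Gronwall's inequality now gives $I(s_*)\le C\varepsilon_0I(s_*)$ with $C=C(n)$. For small $\varepsilon_0$ this forces $I(s_*)=0$. By Proposition 6(b) and Lemma 2(b), $f$ is constant. ∎

## 6. Differences of ovals

**Lemma 10.** *Let $K^j\ne\tilde K^j$ be elements of $X_S$, both converging to $K\in X_S$. Along a subsequence there are $\lambda_j>0$ such that $f^j=(U^j-\tilde U^j)/\lambda_j$ converges locally smoothly on $\mathbb R^N\setminus\{0\}$ to a nonconstant $f\in\mathcal J(K)$.*

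*Proof.* We suppress $j$ where possible, and constants may depend on $K$. Put $\gamma=2+\eta/4$ and $W=W_{\gamma,4}$.

*Step 1: subsolutions.* The support function $h(\nu,t)$ of $M_t$ solves $\partial_th=-\operatorname{tr}\mathsf b^{-1}$ on $(S^n,\bar g)$, where $\mathsf b=\bar\nabla^2h+h\bar g=A^{-1}$. The function $\operatorname{tr}\mathsf b^{-1}$ is convex on positive definite matrices. So $w=\tilde h-h$ satisfies
$$\partial_tw\le\operatorname{tr}\big(A^2(\bar\nabla^2w+w\bar g)\big).$$
The Gauss map solves the harmonic map heat flow, so this reads $(\partial_t-\Delta_{M_t}-|A|^2)(w\circ\nu)\le0$. Thus $g=w(\nu,-U)/H$ satisfies $Pg\ge0$.

Define $\tilde g$ by exchanging the two flows, and put
$$\lambda=\max\Big(\sup_{U\ge1}g/W,\ \sup_{\tilde U\ge1}\tilde g/\tilde W\Big).$$
This is finite by (2.1) and (4.5). It is positive because the two sets differ.

*Step 2: upper bounds.* Suppose $U(x)\ge1$ and $\tilde U(x)<U(x)$. The ray from $x$ in direction $\nu(x)$ leaves $\{\tilde U\le U(x)\}$ after a distance at most $w\le\lambda HW$. On that set $|D\tilde U|\le C\sqrt{U(x)}$. Hence
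$$U-\tilde U\le C\lambda\rho W\quad\text{on }\{U\ge1\},\tag{6.1}$$
and the same holds with the flows exchanged. By the avoidance principle, $|U-\tilde U|$ is bounded on $\{U\le2\}$ by its maximum on $\{U=2\}$. So $f^j$ is locally bounded.

Locally the two flows are graphs converging smoothly to the same limit. The difference of the graph functions solves a linear uniformly parabolic equation. It equals $U-\tilde U$ up to a smoothly convergent nonvanishing factor. So a subsequence of $f^j$ converges smoothly to an even solution $f$ of $Pf=0$. By (6.1) and (4.5), $f\in\mathcal J(K)$.

*Step 3: $f\not\equiv0$.* Exchange the flows if necessary. By Lemma 2(a), there is a point $x$ with $R^2:=U(x)\ge1$, $\rho(x)\le L$ and $g(x)\ge\lambda R^\gamma/2$. Let $\tilde x$ be the point of $\{\tilde U=R^2\}$ with normal $\nu(x)$. Convexity of $U$ gives
$$(U-\tilde U)(\tilde x)=U(\tilde x)-U(x)\ge DU(x)\cdot(\tilde x-x)=g(x)\ge\lambda R^\gamma/2.\tag{6.2}$$
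If $R=R_j$ stays bounded along a subsequence, this shows $f\not\equiv0$.

Suppose instead that $R_j\to\infty$, and rescale both flows and both points by $R_j$. Both flows converge to $\Sigma_S$ by Lemma 1(b). We claim that the rescaled points $\tilde x$ stay bounded.

Write vectors as $(x',x'')\in\mathbb R^S\times(\mathbb R^S)^\perp$. By (4.4), all the numbers $a_i(0),\tilde a_i(0)$, $i\in S$, of the rescaled flows are comparable to $\alpha=1/\log R_j$. By (4.2), the common normal satisfies $|\nu'|\le C\alpha$.

Write $\{\tilde U=1\}$ as $\{|x''|=v(x')\}$, with $v$ concave. Then $|Dv(\tilde x')|\le C\alpha$. On the other hand, fix $\ell$. For large $j$, (4.2) and $|D\tilde U|\le C$ show that the radial derivative of $v$ on $\{|x'|=\ell\}$ is at most $-c\ell\alpha$, with $c$ independent of $\ell$. By concavity the same holds for $|x'|\ge\ell$. Taking $\ell$ large proves the claim.

The argument of Step 2 now shows that a subsequence of $R_j^{-\gamma}f^j(R_j\,\cdot)$ converges to an even solution on $\Sigma_S$. It is defined on all of $\{U>0\}$ and bounded by $CW_{\gamma,5}$. It is nonzero by (6.2) and the claim. This contradicts Lemma 4.

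*Step 4: $f$ is not constant.* If $f$ were a nonzero constant, then $\{U^j=1\}$ and $\{\tilde U^j=1\}$ would be disjoint for large $j$. The distance between disjoint compact flows is nondecreasing. But both flows shrink to the origin at time $0$. ∎

## 7. Proofs of the theorems

We take $\varepsilon$ small enough for the arguments below in all dimensions up to $n$. We use one topological fact twice:

$(*)$ *A proper, continuous, locally injective map from a nonempty connected $k$-manifold to $\mathbb R^k$ is a homeomorphism.*

Indeed, it is a local homeomorphism by invariance of domain. Being proper, it is a covering map.

### Proof of Theorem A

Let $S=\{1,\dots,k\}$ and $V=\{K\in X_S:a_i(0)<\varepsilon\text{ for all }i\in S\}$. By (P2), a rigid motion, a time translation and a dilation put any oval with $k$-dimensional axis into $X_S$, with a given waist point at $e_N$. So it suffices to show that
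$$a=(a_i(0))_{i\in S}:V\to(0,\varepsilon)^S$$
is a homeomorphism.

*Local injectivity.* If this failed, Lemma 10 would give a nonconstant $f\in\mathcal J(K)$ with $f_{ii}(e_N)=0$ for all $i\in S$. This contradicts Proposition 9 if $\varepsilon\le\varepsilon_0$.

*Properness.* Suppose $K^j\in V$ converges to $K\in X$ and $a(K^j)$ converges in $(0,\varepsilon)^S$. Lemma 1 gives $S^-(K)\subset S$. Lemma 8 gives $S\subset S^-(K)\setminus S^+(K)$. So $K\in V$.

*Connectedness.* As $\varepsilon\to0$, any limit of elements of $V$ has $S\subset S^+\subset S^-\subset S$, so it is $\Sigma_S$. Hence $V\subset\mathcal N$ for small $\varepsilon$, with $\mathcal N$ as in the proof of Lemma 8. So $\beta_i'(0)\ge1$ on $V$ for $i\in S$, and $V$ is invariant under the backward flow. Every backward orbit in $X_S$ enters the open set $V$. Any path in $X_S$ between two points of $V$ can therefore be flowed backwards into $V$, while its endpoints stay in $V$. Thus $V$ is nonempty and connected.

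Now apply $(*)$. ∎

### Proof of Theorem B

**Part 1.** The scaling law is a change of variables. Since $X$ is compact and $\mathbf r$ is continuous, it remains to prove bijectivity.

By (4.6), the preimages of the open faces of the cube are the sets $\{S^-=S,\ S^+=T\}$. If $S=T$, both the face and its preimage are single points. Otherwise, removing the factor $\mathbb R^T$ reduces us to the case $T=\emptyset$ in dimension $n-|T|$. So we must show that $(r_i)_{i\in S}:X_S\to(0,\infty)^S$ is bijective. This map is proper, because $X$ is compact and $X_S$ is the full preimage of the face.

Suppose that $K^j\ne\tilde K^j$ have equal radii and both converge to $K\in X_S$. By Lemma 8, the two integrands defining $r_i$ agree outside a fixed compact subinterval of $(0,\infty)$. So the nonconstant $f$ from Lemma 10 satisfies
$$\int_0^\infty\chi'\big(U_{ii}(re_N)/\varepsilon\big)\,f_{ii}(re_N)\,dr=0\qquad(i\in S).\tag{7.1}$$
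The weight is nonnegative and not identically zero. Hence $f_{ii}(re_N)$ vanishes at some $r=e^{s_i}$ in the convex hull of its support. By (4.3), $\beta_i(s_i)\ge1/(2\varepsilon)-C\ge1/\varepsilon_0$ for small $\varepsilon$. This contradicts Proposition 9. So the map is locally injective, and $(*)$ applies.

**Part 2.** For $K\in\mathcal I$, let $F$ be the axis at $-\infty$, and let $e\perp F$ be a unit vector. Using the functional calculus for symmetric matrices, put
$$\mathsf R=\int_0^\infty\chi\big(D^2U(re)|_F/\varepsilon\big)\,dr,\qquad Z(K)=\mathsf R^2(1+\mathsf R^2)^{-1}\oplus1_{F^\perp}.$$
By rotational symmetry this does not depend on $e$, and it is $O(N)$-equivariant. On $X$,
$$Z=\operatorname{diag}(z_1,\dots,z_m,1,1),\qquad z_i=r_i^2/(1+r_i^2).$$
The map $O(N)\times X\to\mathcal I$ is a continuous surjection of compact Hausdorff spaces. So by Part 1, $Z$ is continuous, maps onto $\mathcal Z$, and evolves by $\dot Z=Z-Z^2$.

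Suppose $Z(GK)=Z(K')$, with $K,K'\in X$ and $G\in O(N)$. Comparing eigenvalues and using Part 1 gives $K'=\pi K$ for a permutation $\pi$ of the first $m$ coordinates. Then $\pi^{-1}G$ commutes with $Z(K)$.

If $r_i(K)=r_j(K)<\infty$, the transposition $(ij)$ fixes $K$ by Part 1. So the diagonal matrix $\mathsf Q(K)$ has $\mathsf Q_{ii}=\mathsf Q_{jj}$. Hence $\pi^{-1}G$ preserves the axis and commutes with $\mathsf Q(K)$ there. By (P2) it fixes $K$, so $GK=K'$.

Thus $Z$ is a homeomorphism. The set $\mathcal Z$ is star-shaped about the identity, hence contractible.

**Part 3.** Every element of $\mathcal Z$ commutes with a reflection. So Part 2 identifies $\mathcal I/SO(N)$ with
$$\mathcal O=\{1\ge z_1\ge\dots\ge z_m\ge0\},\qquad\dot z_i=z_i(1-z_i).$$
For $0\le l\le m$ put
$$p_l=z_1\cdots z_l\,(1-z_{l+1})\cdots(1-z_m),$$
and set $p_{-1}=p_{m+1}=0$. We have $p_l/p_{l-1}=z_l/(1-z_l)$ when both terms are positive. So $z\mapsto[p]$ is a bijection from $\mathcal O$ to the projective classes of nonnegative log-concave sequences whose support is a nonempty interval. The flow becomes $[p_l]\mapsto[e^{l\tau}p_l]$.

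Define
$$b_l=p_l-p_{l-1}p_{l+1}/p_l,$$
with $b_l=0$ if $p_l=0$. Then $0\le b_l\le p_l$, and $b_l=p_l$ at both ends of the support of $p$. So $z\mapsto[b]\in\Delta_m$ is continuous and intertwines the flows. It remains to show that it is bijective.

Given $b$, let $l_0\le l_1$ be its first and last nonzero indices. We need a unique $p$ with support $[l_0,l_1]$ that equals $b$ at both ends and satisfies
$$p_l=\Phi_l(p):=\tfrac12b_l+\sqrt{\tfrac14b_l^2+p_{l-1}p_{l+1}}\qquad(l_0<l<l_1).$$
The map $\Phi$ is monotone, and $\Phi_l(p)\le b_l+\frac12(p_{l-1}+p_{l+1})$. Start with all interior values equal to $\min(b_{l_0},b_{l_1})$ and iterate $\Phi$. The iterates increase. They are bounded by the solution of the linear problem $\bar p_l=b_l+\frac12(\bar p_{l-1}+\bar p_{l+1})$ with the same end values. Their limit is a solution.

Suppose two solutions have $\mu=\max_l p_l/\tilde p_l>1$. At the first index $l$ where this maximum is attained, $\Phi_l(p)<\mu\Phi_l(\tilde p)$, a contradiction. So the solution is unique. ∎

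### Proof of Theorem C

Use the coordinates $a\in(0,\varepsilon)^S$ on $V$, and put $u^a=U^a-U^a(e_N)$.

*First derivatives.* Let $a^j\ne\tilde a^j$ both tend to $a$, with $(a^j-\tilde a^j)/|a^j-\tilde a^j|\to v$. By Lemma 10 and Proposition 9, the quotients $(u^{a^j}-u^{\tilde a^j})/|a^j-\tilde a^j|$ converge to the unique $f\in\mathcal J$ with $f(e_N)=0$ and $f_{ii}(e_N)=v_i$ for $i\in S$. This $f$ is linear in $v$. So $a\mapsto u^a\in C^\infty(\mathbb R^N\setminus\{0\})$ is everywhere strictly differentiable, hence $C^1$. Its partial derivatives lie in $\mathcal J$.

*An estimate.* Let $\mathcal S^\mu$ be the Fréchet space of smooth functions on $\mathbb R^N\setminus\{0\}$ with seminorms
$$\sup_{|x|\ge\theta}|x|^{l-\mu-\delta}|D^lg|\qquad(l\ge0,\ \theta>0,\ \delta>0).$$
Let $a$ range over a compact set. By (2.1) and (4.5), $u^a$ is bounded in $\mathcal S^2$ and $1/|Du^a|$ is bounded in $\mathcal S^{-1}$. Also $\mathcal J\subset\mathcal S^2$: apply Proposition 6(b) at every scale, and use (4.5) and the bound on $E$ in Proposition 9.

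We claim that a family of even functions $g\in\mathcal S^2$ is bounded if $P^ag$ is bounded in $\mathcal S^0$ and the numbers $g(e_N)$ and $g_{ii}(e_N)$, $i\in S$, are bounded.

To see this, suppose $\|g\|_{\gamma,4}$ is unbounded for some $\gamma\in(2,2+\eta/2)$. Normalize and apply Lemma 3. Case (II) contradicts Lemmas 1(b) and 4. In case (I), the limit extends forward in time to a nonzero element of $\mathcal J$ with zero data at $e_N$, contradicting Proposition 9. So all these norms are bounded. The claim follows on $\Omega$ from (3.2) and (4.5). On $\{|x|\ge\theta\}\setminus\Omega$ it follows from linear parabolic theory on closed hypersurfaces over a bounded time interval.

*Higher derivatives.* Suppose that the iterated difference quotients of $u^a$ in $a$, up to order $q$, are locally bounded in $\mathcal S^2$. Then those of the second and first order coefficients of $P^a$ are locally bounded in $\mathcal S^0$ and $\mathcal S^{-1}$, respectively.

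The function $f^a=\partial_{a_i}u^a$ solves $P^af^a=0$, and its data at $e_N$ do not depend on $a$. Take difference quotients of this equation. The claim bounds those of $f^a$ successively for the orders $0,\dots,q$. Integrating in $a$ bounds those of $u^a$ up to order $q+1$. By induction, $u^a(x)$ is smooth in $(a,x)$.

*Conclusion.* It follows that $\mathbf r$ is a smooth function of $a$. Its differential is invertible by the argument following (7.1). This proves smoothness in $\mathbf r$ on $\mathbf r(V)$. The dilates of $\mathbf r(V)$ cover $(0,\infty)^k$, and $U^{\lambda\mathbf r}(x)=\lambda^2U^{\mathbf r}(x/\lambda)$. So smoothness holds everywhere.

The functions $1,\partial_{r_1}u^{\mathbf r},\dots,\partial_{r_k}u^{\mathbf r}$ are linearly independent solutions in $\mathcal S^2$. By Lemmas 5(a) and 2(b), the even solutions of growth $O(|x|^\gamma)$ form a space of dimension at most $k+1$. So these functions are a basis. ∎
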